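\documentclass[10pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{quest}[lemma]{Question}

\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matN}{\mathbb{N}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nota}[1]{\caption{\footnotesize{#1}}}

\title{A Rips Construction for Closed Hyperbolic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the quotient of the fundamental group of a closed hyperbolic 4-manifold by a finitely generated normal subgroup. This is impossible in lower dimensions. The manifolds are tessellated by right-angled 120-cells, and finite generation is obtained by showing that a finite portion of an infinite cubulated covering carries its fundamental group. As an application we find an expanding family of closed hyperbolic 4-manifolds whose fundamental groups have bounded rank.
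\end{abstract}

\maketitle

\section{Introduction}

Finitely generated normal subgroups of lattices are the most concrete source of geometrically infinite hyperbolic manifolds. Let $M$ be a closed real hyperbolic $n$-manifold and consider an exact sequence
\begin{equation}\label{sequence:eqn}
1 \longrightarrow N \longrightarrow \pi_1(M) \longrightarrow Q \longrightarrow 1
\end{equation}
with $N$ non-trivial and finitely generated. The group $Q$ is then finitely presented. In this article we study which groups $Q$ can occur.

In low dimensions the answer is classical. If $n=2$ then $Q$ is finite \cite{G}. If $n=3$ then $Q$ is virtually cyclic, by a theorem of Hempel and Jaco, see \cite[Theorem 11.1]{He}.

For $n\geq 4$ many examples with $Q=\matZ$ have been found in recent years, both compact and cusped. Some are built by colouring right-angled polytopes \cite{JNW,BM,IMM5,IMM8,Guo}, while a theorem of Kielak \cite{Ki} provides others in every dimension. These constructions start from cohomology classes, so they produce abelian quotients. To our knowledge it was open, in every dimension, whether $Q$ can even contain a non-abelian free group. The same question has a positive answer for complex hyperbolic surfaces \cite{Ka1}, see also \cite[Theorem 10.13]{Ka2}. It has a negative answer for irreducible right-angled Artin groups \cite{CL}.

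If $\pi_1(M)$ is replaced by an arbitrary Gromov hyperbolic group, then every finitely presented $Q$ occurs. This is the construction of Rips \cite{R}, refined by Haglund and Wise \cite{HW}. The groups that they build are 2-dimensional small cancellation groups, and are far from being lattices. We show that the same conclusion holds for closed manifolds of constant curvature, in the first dimension where this is possible.

\begin{teo}\label{main:teo}
For every finitely presented group $Q$ there are a closed orientable hyperbolic 4-manifold $M$ and a surjective homomorphism $\pi_1(M)\to Q$ whose kernel is infinite and finitely generated.
\end{teo}

The manifold $M$ is a finite orbifold covering of the right-angled 120-cell. We list three consequences, proved in Section \ref{questions:section}. The first one describes the large scale geometry of the covering associated with $N$.

\begin{cor}\label{action:cor}
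Every finitely presented group acts freely, properly and cocompactly by isometries on a complete hyperbolic 4-manifold with finitely generated fundamental group. In particular such a manifold can have a Cantor set of ends.
\end{cor}

Biringer and Souto \cite{BS} proved that there are only finitely many closed hyperbolic 3-manifolds with a given upper bound on the rank of the fundamental group and given positive lower bounds on the injectivity radius and on the first eigenvalue $\lambda_1$ of the Laplacian. This fails in dimension four.

\begin{cor}\label{expander:cor}
There is a sequence of closed hyperbolic 4-manifolds with volume tending to infinity, with fundamental groups of bounded rank, and with injectivity radius and $\lambda_1$ bounded away from zero.
\end{cor}

Battista \cite{Ba} proved, by a computer calculation, that some infinite cyclic coverings of hyperbolic 4- and 5-manifolds are infinitesimally rigid. For suitable $Q$ our coverings are rigid for a formal reason.

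\begin{cor}\label{rigid:cor}
If $Q$ is infinite and has no non-trivial finite quotient, the covering of $M$ associated with the kernel in Theorem \ref{main:teo} is geometrically infinite and infinitesimally rigid.
\end{cor}

As in \cite{Ba}, we look for a finite portion of a covering that carries its fundamental group. There, a cocycle on an infinite cubulated covering is viewed on the fundamental groupoid, as a collection of data on the edges subject to one equation for each square, and is shown to be determined by its values on a finite subcomplex. We prove a similar statement for the sections of a covering instead of cocycles. We arrange that the square relations propagate every section from a finite portion of the $Q$-covering of $M$ to the whole of it, and this means that $N$ is finitely generated.

The other tools are the Morse theory of Bestvina and Brady \cite{BB} and the states of Jankiewicz, Norin and Wise \cite{JNW}, with weights as in \cite{BM}. The use of local isometries of cube complexes, and of partial moves completed by the identity, follows \cite{HW}. No computer is needed: the only explicit calculation is the one in Section \ref{120:section}.

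\subsection*{Structure of the paper}
In Section \ref{states:section} we recall colourings and states, and we formulate a criterion for a right-angled Coxeter group to have finite index subgroups as in Theorem \ref{main:teo}.

In Section \ref{model:section} we build a combinatorial model for the $Q$-covering. It involves an auxiliary bipartite graph $L$ that depends on $Q$.

In Section \ref{labels:section} we use states to reproduce the graph $L$ among the faces of a fixed convex region.

In Section \ref{finite:section} we show that a finite portion of the covering carries its fundamental group, and we prove the criterion.

In Section \ref{120:section} we check that the criterion applies to the 120-cell. Section \ref{questions:section} contains the corollaries and some questions.

\section{Colourings and States}\label{states:section}

We fix here the notation and isolate the property of the 120-cell that we need. We refer to \cite{D} for Coxeter groups.

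\subsection{Right-angled Coxeter groups}
Let $\Delta$ be a finite simplicial graph. We write $x\sim x'$ if two vertices are adjacent, and $\lk(x)$ for the set of neighbours of $x$. The group $W(\Delta)$ is generated by the vertices, with relations $x^2=1$ for all $x$ and $xx'=x'x$ for $x\sim x'$. A set $X$ of vertices generates a subgroup $W_X$. This is the right-angled Coxeter group of the subgraph spanned by $X$, and it is a retract of $W(\Delta)$.

The Cayley graph of $W(\Delta)$, whose edges join $g$ to $gx$, is the 1-skeleton of a CAT(0) cube complex, the \emph{Davis complex}. A subgroup that preserves a connected subgraph of the Cayley graph, and has finitely many orbits on its vertices, is finitely generated.

A \emph{colouring} is a map $\kappa$ from the vertices to $\{1,\ldots,c\}$ that separates adjacent vertices. It induces a homomorphism $W(\Delta)\to(\matZ/2\matZ)^c$ with torsion-free kernel. If $\Delta$ is the adjacency graph of the facets of a compact right-angled polytope $P\subset\matH^n$, then $W(\Delta)$ is the reflection group of $P$, and this kernel is the fundamental group of a closed orientable hyperbolic $n$-manifold.

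\subsection{Pushing paths down}
We need the following elementary form of Bestvina--Brady theory \cite{BB}.

\begin{lemma}\label{descent:lemma}
Let $G$ be a connected graph, $t$ a function from its vertices to $\matN$, and $r_0\in\matN$. For a vertex $v$, let $G_{<v}$ be the subgraph spanned by the vertices where $t<t(v)$. The neighbours of $v$ in $G_{<v}$ are its \emph{lower neighbours}. Suppose that whenever $t(v)>r_0$:
\begin{enumerate}
\item $v$ has some lower neighbours, and they all lie in one component of $G_{<v}$;
\item this component is the same for $v$ and for any adjacent $v'$ with $t(v')=t(v)$.
\end{enumerate}
Then the vertices where $t\leq r_0$ span a connected subgraph.
\end{lemma}
\begin{proof}
Join two such vertices by a path, and let $r$ be the maximum of $t$ along it. Suppose that $r>r_0$ and consider a maximal subpath on which $t=r$. By (1) and (2), the vertices that precede and follow it are joined by a path on which $t<r$. Replacing all such subpaths we decrease $r$, and we iterate.
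\end{proof}

\subsection{States}
Let $S$ be a graph with a colouring $\kappa$, and let $V_0<W(S)$ be the kernel of the colouring homomorphism. A \emph{state} assigns a non-zero integer $s(x)$ to each vertex $x$. It is \emph{legal} if, for every choice of signs $\varepsilon_1,\ldots,\varepsilon_c$, the vertices $x$ with $\varepsilon_{\kappa(x)}s(x)<0$ span a non-empty connected subgraph.

For $g\in W(S)$ let $\varepsilon_l(g)=\pm1$ be the parity of the number of letters of colour $l$ in $g$. We define $h\colon W(S)\to\matZ$ by
\[ h(1)=0,\qquad h(gx)=h(g)+\varepsilon_{\kappa(x)}(g)\,s(x). \]
This is well defined because adjacent vertices have distinct colours. The restriction $\chi$ of $h$ to $V_0$ is a homomorphism, and $h(vg)=\chi(v)+h(g)$ for $v\in V_0$.

\begin{prop}\label{state:prop}
The following hold.
\begin{enumerate}
\item If $s$ is legal then $\ker\chi$ is finitely generated.
\item Let $X\subset S$. If any two vertices of $X$ with the same colour have the same value of $s$, then the oscillation of $h$ on the cosets $gW_X$ is uniformly bounded.
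\item If $\kappa(x)=\kappa(x')$ and $s(x)\neq s(x')$, then $gxx'g^{-1}$ lies in $V_0\setminus\ker\chi$ for every $g$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) we apply Lemma \ref{descent:lemma} to the Cayley graph, with $t=|h|$ and $r_0=2\max|s|$. If $t(g)>r_0$, no neighbour of $g$ has the same value of $t$, and the generators $x$ for which $gx$ is lower span a non-empty connected graph. If two of them commute then $gxx'$ is also lower than $g$. So $\{|h|\leq r_0\}$ is connected, and $\ker\chi$ has finitely many orbits on it.

Along a word, the letters of a given colour contribute to $h$ with alternating signs. This gives (2). It also gives $h(gxx')-h(g)=\pm(s(x)-s(x'))$, and hence (3).
\end{proof}

\subsection{The graph of faces}
Let $W=W(\Delta)$ and split the vertices of $\Delta$ as $S\sqcup\calB_1\sqcup\calB_2$, with no edges inside $\calB_1$ or inside $\calB_2$. Let $\calG$ be the bipartite graph spanned by $\calB=\calB_1\cup\calB_2$. For $f\in\calB$ we set $H_f=W_{\lk(f)\cap S}$.

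A \emph{face of type $f$} is a pair $[g,f]=(gH_f,f)$ with $g\in W_S$. The faces are the vertices of a graph $\calX$, in which $[g,f]$ is joined to $[g,f']$ for all $g\in W_S$ and all adjacent $f,f'\in\calB$. The group $W_S$ acts on $\calX$ on the left with finitely many orbits, and the stabilizer of $[g,f]$ is $gH_fg^{-1}$. When $\Delta$ comes from a polytope $P$, the faces are the facets of the convex region $W_S\cdot P$, and adjacent faces meet at right angles.

\begin{defn}\label{good:defn}
A function $h\colon W_S\to\matZ$ is \emph{adapted} to an edge $\{f,f'\}$ of $\calG$ if there are a finite index subgroup $V_0<W_S$ and a homomorphism $\chi\colon V_0\to\matZ$ such that:
\begin{itemize}
\item $h(vg)=\chi(v)+h(g)$ for $v\in V_0$, and $\ker\chi$ is finitely generated;
\item $h$ has uniformly bounded oscillation on the cosets $gH_f$ and $gH_{f'}$;
\item $\chi$ is non-trivial on the stabilizer in $V_0$ of each face of type different from $f$ and $f'$.
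\end{itemize}
The splitting is \emph{good} if $\calG$ is connected and contains a cycle, every vertex of $S$ has a neighbour in $\calB$, and every edge of $\calG$ has an adapted function.
\end{defn}

If the splitting is good then $\calX$ is connected. Indeed the faces $[g,f]$ with a fixed $g$ span a copy of $\calG$, and for each $x\in S$ the copies given by $g$ and $gx$ share a vertex.

\begin{teo}\label{criterion:teo}
Suppose that $\Delta$ has a good splitting. For every finitely presented group $Q$ there are a finite index subgroup $\Gamma<W(\Delta)$, contained in the kernel of a colouring homomorphism, and a surjection $\Gamma\to Q$ with infinite and finitely generated kernel.
\end{teo}

The next three sections are devoted to the proof.

\section{A Model for the Infinite Covering}\label{model:section}

Here we solve the problem for an auxiliary Coxeter group, which we are free to choose in terms of $Q$. Let $I=\{1,2,3,4\}$.

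\begin{prop}\label{model:prop}
For every finitely presented group $Q$ there are a finite bipartite graph $L$ without isolated vertices, with sides $L_1$ and $L_2$, and a transitive right action of $W(L)$ on $\Omega=Q\times I\times I$ such that:
\begin{enumerate}
\item the action commutes with the left action of $Q$;
\item for every $\alpha\in L$ the subgroup $W_{\lk(\alpha)}$ has finitely many orbits on $\Omega$;
\item the stabilizer of $\omega_0=(1,1,1)$ is finitely generated;
\item each side of $L$ contains a vertex that fixes $\omega_0$.
\end{enumerate}
\end{prop}

\subsection{The moves}
Write $Q$ as a quotient of a free group $F$ of finite positive rank, by finitely many relators of length at most four. Let $Y\subset F$ consist of the generators, their inverses, and $1$. A \emph{pattern} is a function $I\to Y$ that takes the value $1$ at least twice. Let $G$ be either $F$ or $Q$, and set $\Omega_G=G\times I\times I$.

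A \emph{row move} is a triple $(p,p',\gamma)$, where $p\neq p'$ are in $I$ and $\gamma$ is a pattern. We identify it with $(p',p,\gamma^{-1})$. It acts on $\Omega_G$ as the involution that exchanges
\[ (g,p,q)\longleftrightarrow(g\gamma(q),p',q)\qquad\text{for all }g,q, \]
and fixes the other points. In the same way a \emph{column move} $(q,q',\delta)$ exchanges $(g,p,q)$ and $(g\delta(p),p,q')$ for all $g,p$. These two involutions commute if and only if
\begin{equation}\label{flat:eqn}
\gamma(q)\,\delta(p')=\delta(p)\,\gamma(q')\qquad\text{in }G.
\end{equation}
Let $L_G$ be the bipartite graph whose sides are the row moves and the column moves, with an edge whenever (\ref{flat:eqn}) holds. The group $W(L_G)$ acts transitively on $\Omega_G$, commuting with $G$. Let $K_G$ be the stabilizer of $(1,1,1)$.

We take $L=L_Q$. Property (1) is clear, and the moves $(3,4,\gamma)$ give (4).

\subsection{The links}
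We prove (2), which also shows that there are no isolated vertices. By symmetry we may consider a row move $\alpha=(p_1,p_2,\gamma)$. We show that $W_{\lk(\alpha)}$ is transitive on $Q\times\{p\}\times I$ for each $p$.

Pick $q_1\neq q_2$ where $\gamma$ equals $1$, and pick $y\in Y$. Let $\delta$ be equal to $y$ on $\{p\}$ if $p\notin\{p_1,p_2\}$, and equal to $y$ on $\{p_1,p_2\}$ otherwise, and let it be $1$ elsewhere. The column move $(q_1,q_2,\delta)$ is adjacent to $\alpha$ and sends $(g,p,q_1)$ to $(gy,p,q_2)$. As $y$ varies, these moves act transitively on $Q\times\{p\}\times\{q_1,q_2\}$. For any other $q$, take $\delta(p_1)=\gamma(q)$ and $\delta=1$ elsewhere. Then $(q,q_1,\delta)$ is adjacent to $\alpha$ and sends $(g,p,q)$ into $Q\times\{p\}\times\{q_1\}$.

\subsection{The stabilizer}
We prove (3), starting from the free group.

\begin{lemma}
The group $K_F$ is finitely generated.
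\end{lemma}
\begin{proof}
For $w\in W(L_F)$ write $(1,1,1)w=(g,p,q)$, and let $t(w)$ be the length of $g$. We check the hypotheses of Lemma \ref{descent:lemma} on the Cayley graph, with $r_0=0$. Suppose that $g\neq1$ and let $y$ be the unique letter such that $gy$ is shorter than $g$.

The row moves that lower $t$ at $w$ are those of the form $(p,p',\gamma)$ with $\gamma(q)=y$. We call one \emph{standard} if $\gamma=1$ away from $q$, and we use the same terms for column moves. Given a lowering row move, choose $q'$ with $\gamma(q')=1$. By (\ref{flat:eqn}) it commutes with the standard column move from $q$ to $q'$, and their composition leads to $(gy,p',q')$, which is lower than $w$. The same holds with rows and columns exchanged, and it holds for any pair formed by a standard row move and a standard column move. This proves the first hypothesis.

Now let $\alpha$ be a move with $t(w\alpha)=t(w)$, say a row move with pattern $\gamma$. Choose $q'\neq q$ with $\gamma(q')=1$. There are two cases:
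\begin{itemize}
\item if $\alpha=(p,p',\gamma)$ with $\gamma(q)=1$, set $\delta(p)=\delta(p')=y$;
\item if $\alpha=(p_1,p_2,\gamma)$ with $p\notin\{p_1,p_2\}$, set $\delta(p)=y$ and $\delta(p_1)=\gamma(q)$.
\end{itemize}
Let $\delta=1$ elsewhere. In both cases $\beta=(q,q',\delta)$ commutes with $\alpha$. The elements $w\beta$ and $w\alpha\beta=w\beta\alpha$ are adjacent, and they are lower neighbours of $w$ and $w\alpha$. This proves the second hypothesis.

So $\{t=0\}$ is connected, and $K_F$ has at most 16 orbits on it.
\end{proof}

The graph $L_Q$ is obtained from $L_F$ by adding edges, so there is a surjection $\theta\colon W(L_F)\to W(L_Q)$. Let $B<W(L_F)$ be the stabilizer of $(1,1)\in I\times I$. The formula $(1,1,1)w=(\phi(w),1,1)$ defines a surjective homomorphism $\phi\colon B\to F$ with kernel $K_F$. If $R$ is the kernel of $F\to Q$, then $\theta^{-1}(K_Q)=\phi^{-1}(R)$.

Write a relator as $y_1y_2y_3y_4$ with $y_l\in Y$. Consider the row move $\alpha=(1,2,\gamma)$ and the column move $\beta=(1,2,\delta)$, where
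\[ \gamma(1)=y_1,\qquad\delta(2)=y_2,\qquad\gamma(2)=y_3^{-1},\qquad\delta(1)=y_4^{-1}, \]
and all other values are $1$. They are adjacent in $L_Q$, so $\alpha\beta\alpha\beta\in\ker\theta$, and $\phi(\alpha\beta\alpha\beta)$ is the given relator. Since $\ker\theta$ is normal in $B$ we get $\phi(\ker\theta)=R$. Therefore $\phi^{-1}(R)=K_F\cdot\ker\theta$, and $K_Q=\theta(K_F)$ is finitely generated. This concludes the proof of Proposition \ref{model:prop}.

\section{Labelling the Faces}\label{labels:section}

We now fix a good splitting of $\Delta$ and we reproduce the graph $L$ inside $\calX$. The faces with type in $\calB_1$ will receive labels in $L_1$, and those with type in $\calB_2$ will receive labels in $L_2$. In this way each type has its own \emph{side} of $L$. Some faces will stay unlabelled.

\begin{prop}\label{labels:prop}
Let $L$ be any finite bipartite graph without isolated vertices. There is a partial labelling of the faces, invariant under a finite index subgroup $V<W_S$, such that:
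\begin{itemize}
\item[(a)] adjacent labelled faces have adjacent labels;
\item[(b)] for every edge $\{\alpha,\beta\}$ of $L$, the faces labelled $\alpha$ or $\beta$ span a connected subgraph $\calX_{\alpha\beta}$, in which both labels occur;
\item[(c)] for every face $y$ there is an $\alpha\in L$ such that every label in $\lk(\alpha)$ occurs on some face adjacent to $y$.
\end{itemize}
\end{prop}

The idea is that an adapted function confines the faces of two adjacent types to bounded heights, and the faces lying in one long interval of heights already suffice to keep $\calX$ connected. So we can use different intervals for different labels.

\begin{proof}
Since $\calG$ is connected and contains a cycle, we can orient its edges so that every $f$ has an outgoing edge. We choose one, denote it by $f\to f^+$, and call it \emph{preferred}.

We process the edges of $\calG$ one at a time. At each stage every face $y$ has a set $\Lambda(y)$ of \emph{allowed} labels, and these sets can only shrink. The function $\Lambda$ is invariant under a finite index subgroup $V<W_S$, on which the homomorphisms of all the adapted functions are defined. For an edge $\{\alpha,\beta\}$ of $L$, let $\calX_{\alpha\beta}$ be spanned by the faces that allow $\alpha$ or $\beta$. We maintain the following properties.
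\begin{enumerate}
\item Every $\calX_{\alpha\beta}$ is non-empty and connected.
\item Let $y$ have type $f$. If $f\to f^+$ has not been processed, every label on the side of $f^+$ is allowed by some neighbour of $y$ of type $f^+$. If it has been processed, there is a label $\alpha(y)$ such that $\Lambda(y)\subset\{\alpha(y)\}$ and every label in $\lk(\alpha(y))$ is allowed by some neighbour of $y$ of type $f^+$.
\item If two faces are adjacent and the edge between their types has been processed, each label allowed by the first is adjacent to each label allowed by the second.
\end{enumerate}
Note that (2) has the following consequence:
\begin{itemize}
\item[($*$)] every vertex of $\calX_{\alpha\beta}$ of type $f$ has a neighbour in $\calX_{\alpha\beta}$ of type $f^+$.
\end{itemize}
At the start each face allows all the labels on its side. The three properties hold because $\calX$ is connected.

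\medskip
\emph{Heights.} We process an edge $f\to f'$. Let $h$ and $\chi$ be adapted to it, and let $D$ bound the oscillation of $h$. We call a face \emph{special} if it has type $f$ or $f'$, and \emph{ordinary} otherwise. The \emph{height} $\eta(y)$ of a special face $y$ is the minimum of $h$ on its coset. Adjacent special faces have heights differing by at most $D$, and $\eta(vy)=\chi(v)+\eta(y)$ for $v\in V$.

The group $K=V\cap\ker\chi$ is finitely generated. It has finitely many orbits of ordinary faces, since $\chi$ is non-trivial on their stabilizers. Given an edge $\{\alpha,\beta\}$, choose a finite connected subgraph $\calZ\subset\calX_{\alpha\beta}$ containing a vertex $y_0$, its images under a finite generating set of $K$, and a representative of each $K$-orbit of ordinary faces of $\calX_{\alpha\beta}$. Then $K\calZ$ is connected, it contains all the ordinary faces of $\calX_{\alpha\beta}$, and its special faces have bounded height. The same is true of its translates by $V$. Hence every large enough integer $R>4D$ satisfies the following, for every interval $J$ of length $R$.
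\begin{itemize}
\item[(i)] Each $\calX_{\alpha\beta}$ has a non-empty connected subgraph that contains all its ordinary faces, and whose special faces have height in $J$.
\item[(ii)] If $y$ is ordinary and $y'$ is special, some $v\in V$ fixing $y$ satisfies $\eta(vy')\in J$.
\end{itemize}
For (ii) we use that there are only finitely many $V$-orbits of faces $y$.

\medskip
\emph{The new labels.} Consider the intervals $J_m=[2mR,(2m+1)R]$, for $m\in\matZ$. Assign to $J_m$ a label $\alpha_m$, running periodically through all the labels on the side of $f$. We modify $\Lambda$ as follows.
\begin{itemize}
\item If $y$ has type $f$, we intersect $\Lambda(y)$ with $\{\alpha_m\}$ if $\eta(y)\in J_m$, and we make it empty if $\eta(y)$ lies in no $J_m$.
\item If $y'$ has type $f'$, we intersect $\Lambda(y')$ with $\lk(\alpha_m)$ if $\eta(y')$ is at distance at most $D$ from $J_m$, and we leave it unchanged if there is no such $m$.
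\end{itemize}
By periodicity the new $\Lambda$ is invariant under a finite index subgroup of $V$. Property (3) holds by construction.

We check (2) for a face $y$ of type $f_0$. Nothing needs to be checked if $f_0^+\notin\{f,f'\}$. Suppose that $f_0^+\in\{f,f'\}$ and $y$ is ordinary, and let $y'$ be a neighbour of type $f_0^+$ that allowed $\beta$. Choose $m$ with $\alpha_m=\beta$ if $f_0^+=f$, and with $\alpha_m\sim\beta$ if $f_0^+=f'$. By (ii) some translate $vy'$ is adjacent to $y$ and has height in $J_m$, so it still allows $\beta$.

In the remaining case $f_0=f$ and the edge being processed is preferred. Let $J_m$ be an interval closest to $\eta(y)$ and set $\alpha(y)=\alpha_m$. Then $\Lambda(y)\subset\{\alpha_m\}$. Since $R>4D$, the neighbours of $y$ of type $f'$ are at distance more than $D$ from all the other intervals, so they lose no label in $\lk(\alpha_m)$. This proves (2).

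We check (1) for an edge $\{\alpha,\beta\}$ with $\alpha$ on the side of $f$. Apply (i) to an interval $J_m$ with $\alpha_m=\alpha$. The resulting connected subgraph survives in the new $\calX_{\alpha\beta}$, and contains all its ordinary faces. Since $(f')^+\neq f$, property ($*$) joins each remaining vertex to an ordinary face in at most two steps. This proves (1).

\medskip
When all the edges have been processed each face allows at most one label, which we assign to it. Now (a) follows from (3), (b) from (1) and ($*$), and (c) from (2).
\end{proof}

\section{The Finite Portion of the Covering}\label{finite:section}

In this section we prove Theorem \ref{criterion:teo}. Given $Q$, we take $L$ and $\Omega$ from Proposition \ref{model:prop}, and then $V$ and the labelling from Proposition \ref{labels:prop}.

\subsection{The covering}
Let $U=V\backslash W_S$, a finite set. For $u=Vg$ and $f\in\calB$, let $\ell(u,f)\in W(L)$ be the label of $[g,f]$, or the identity if this face is unlabelled. We let $W$ act on the right on $\Xi=U\times\Omega$ by
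\[ (u,\omega)x=(ux,\omega)\ \text{ for }x\in S,\qquad(u,\omega)f=\big(u,\omega\,\ell(u,f)\big)\ \text{ for }f\in\calB. \]
The relations of $W$ are satisfied. Indeed if $x\sim f$ then $[gx,f]=[g,f]$, and if $f\sim f'$ then $\ell(u,f)$ and $\ell(u,f')$ commute by (a). The action is transitive, because all the labels occur, and it commutes with the left action of $Q$. When $\Delta$ comes from a polytope $P$, the set $\Xi$ enumerates the copies of $P$ in an orbifold covering.

Let $N_0$ be the stabilizer of $\xi_0=(V,\omega_0)$. Our aim is the following.

\begin{prop}\label{fg:prop}
The group $N_0$ is finitely generated.
\end{prop}

\subsection{The finite portion}
Let $K<W(L)$ be the stabilizer of $\omega_0$. Let $Z\subset\Omega$ be the image of $\omega_0$ under a ball of $W(L)$, and set $\widetilde Z=\{w\in W(L):\omega_0w\in Z\}$. By Proposition \ref{model:prop} we can take the ball so large that:
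\begin{itemize}
\item[(Z1)] $\widetilde Z$ spans a connected subgraph of the Cayley graph of $W(L)$;
\item[(Z2)] for each $\alpha\in L$, every $W_{\lk(\alpha)}$-orbit in $\Omega$ contains a point $\omega$ with $\omega\in Z$ and $\omega\alpha\in Z$.
\end{itemize}
For (Z1) it suffices that the ball contains a generating set of $K$.

For every $\xi$ in the finite set $U\times Z$ choose $g_\xi\in W$ with $\xi_0g_\xi=\xi$, and take $g_{\xi_0}=1$. Let $E<N_0$ be generated by the finitely many elements $g_\xi\,x\,g_{\xi x}^{-1}$, where $x$ is a vertex of $\Delta$ and both $\xi$ and $\xi x$ lie in $U\times Z$. Consider the equivariant map
\[ \pi\colon E\backslash W\longrightarrow\Xi,\qquad Eg\longmapsto\xi_0g. \]
The formula $\xi\mapsto Eg_\xi$ defines a section of $\pi$ over $U\times Z$, which commutes with each generator that does not lead out of $U\times Z$. We will extend it to a $W$-equivariant section over $\Xi$. Then $N_0$ fixes the coset $E$, so $N_0=E$ and Proposition \ref{fg:prop} follows.

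\subsection{Completing squares}
A \emph{lift over $\omega\in\Omega$} is a $W_S$-equivariant map $\sigma\colon U\to E\backslash W$ with $\pi\sigma(u)=(u,\omega)$. We already have a lift $\sigma_\omega$ over each $\omega\in Z$.

Let $\alpha\in L$. Two lifts $\sigma$ over $\omega$ and $\sigma'$ over $\omega\alpha$ are \emph{$\alpha$-related} if
\[ \sigma(u)f=\sigma'(u)\qquad\text{whenever }\ell(u,f)=\alpha. \]
This relation is symmetric. A lift is determined by one of its values, so it is $\alpha$-related to at most one lift. If $\omega$ and $\omega\alpha$ are in $Z$ then $\sigma_\omega$ and $\sigma_{\omega\alpha}$ are $\alpha$-related.

\begin{lemma}\label{square:lemma}
Let $\alpha\sim\beta$. Suppose that a lift $\sigma$ over $\omega$ is $\alpha$-related to $\sigma^\alpha$ and $\beta$-related to $\sigma^\beta$. Then there is a lift over $\omega\alpha\beta$ that is $\beta$-related to $\sigma^\alpha$ and $\alpha$-related to $\sigma^\beta$.
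\end{lemma}
\begin{proof}
For a vertex $y=[g,f]$ of $\calX_{\alpha\beta}$ we define $\lambda(y)\in E\backslash W$ by
\[ \lambda(y)=\begin{cases}\sigma^\beta(Vg)\,fg^{-1}&\text{if $y$ is labelled $\alpha$,}\\ \sigma^\alpha(Vg)\,fg^{-1}&\text{if $y$ is labelled $\beta$.}\end{cases} \]
This does not depend on the representative $g$, because $H_f$ commutes with $f$. If $[g,f]$ and $[g,f']$ are adjacent, with labels $\alpha$ and $\beta$, then
\[ \lambda([g,f])=\sigma(Vg)\,f'fg^{-1}=\sigma(Vg)\,ff'g^{-1}=\lambda([g,f']). \]
By (b) the function $\lambda$ is constant, with some value $\lambda_0$. Since $\lambda(vy)=\lambda(y)v^{-1}$ for $v\in V$, the point $\lambda_0$ is fixed by $V$. So $\sigma'(Vg)=\lambda_0g$ is a well defined $W_S$-equivariant map. It satisfies $\sigma'(u)=\sigma^\beta(u)f$ when $\ell(u,f)=\alpha$, and $\sigma'(u)=\sigma^\alpha(u)f$ when $\ell(u,f)=\beta$. Hence it is the required lift.
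\end{proof}

We use the following standard result, see \cite[Proposition II.4.14]{BH} and \cite[Section 2]{HW}.

\begin{fact}\label{convex:fact}
Consider a combinatorial map from a connected square complex to a CAT(0) square complex. If it sends each vertex link isomorphically onto a full subgraph of the corresponding link, then it is an embedding with convex image.
\end{fact}

\subsection{Extending the section}
We can now prove Proposition \ref{fg:prop}. Consider the graph whose vertices are the pairs $(w,\sigma)$, with $w\in W(L)$ and $\sigma$ a lift over $\omega_0w$. We join $(w,\sigma)$ to $(w\alpha,\sigma')$ when the two lifts are $\alpha$-related, and we fill the squares given by Lemma \ref{square:lemma}. The resulting square complex maps to the Davis complex $\Sigma$ of $W(L)$, which has dimension two because $L$ is bipartite. By the same lemma the map satisfies the link condition of Fact \ref{convex:fact}.

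By (Z1) the vertices $(w,\sigma_{\omega_0w})$ with $w\in\widetilde Z$ lie in a single component $\Sigma'$. This component embeds in $\Sigma$ as a convex subcomplex. The hyperplane of $\Sigma$ dual to an edge $\{w,w\alpha\}$ is also dual to $\{wa,wa\alpha\}$ for all $a\in W_{\lk(\alpha)}$. So by (Z2) every hyperplane of $\Sigma$ crosses $\Sigma'$. A convex subcomplex with this property is the whole complex.

Thus $\Sigma'$ contains exactly one vertex $(w,\sigma)$ for each $w$. The group $K$ acts by $k(w,\sigma)=(kw,\sigma)$, and it preserves $\Sigma'$ because it preserves the vertices over $\widetilde Z$. Hence $\sigma$ depends only on $\omega=\omega_0w$, and we denote it by $\sigma_\omega$. We have obtained a section
\[ (u,\omega)\longmapsto\sigma_\omega(u) \]
of $\pi$ that extends the given one. It commutes with the generators in $S$, and with $f\in\calB$ at all the points where the corresponding face is labelled.

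It remains to consider an unlabelled face $y=[g,f]$. Let $\Omega_y$ be the set of those $\omega$ for which $\sigma_\omega(Vg)f=\sigma_\omega(Vg)$. It does not depend on the representative $g$, and it contains $Z$. Suppose that $y$ has a neighbour labelled $\beta$, and choose $g$ so that this neighbour is $[g,f']$. Then $\sigma_{\omega\beta}(Vg)=\sigma_\omega(Vg)f'$. Since $f$ and $f'$ commute, $\Omega_y$ is invariant under $\beta$. By (c) it is invariant under some $W_{\lk(\alpha)}$, and by (Z2) it is the whole of $\Omega$.

The section is therefore $W$-equivariant, and Proposition \ref{fg:prop} is proved.

\subsection{Proof of Theorem \ref{criterion:teo}}
The group $Q$ acts freely on $\Xi$ with finite quotient $U\times I\times I$. Let $\Gamma_0<W$ be the stabilizer of the image of $\xi_0$. It has finite index, and its action on $\xi_0$ gives a surjection $\Gamma_0\to Q$ with kernel $N_0$. This kernel contains $V$, so it is infinite.

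Choose a colouring of $\Delta$ in which $\calB_1$ and $\calB_2$ are the colour classes 1 and 2, and let $\nu\colon W\to(\matZ/2\matZ)^c$ be its homomorphism. The retraction $W\to W_S$ sends $\Gamma_0$ into $V$, so
\[ \nu(\Gamma_0)\subset\nu(V)+\langle e_1,e_2\rangle. \]
By Proposition \ref{model:prop}(4), both sides contain a face $[g,f]$ whose label fixes $\omega_0$, and for such a face $gfg^{-1}\in N_0$. Hence $\nu(N_0)$ contains $\nu(V)$, $e_1$ and $e_2$, so that $\nu(N_0)=\nu(\Gamma_0)$. It follows that $\Gamma=\Gamma_0\cap\ker\nu$ still surjects onto $Q$. The kernel has finite index in $N_0$, so it is infinite and finitely generated. \qed

\section{The 120-cell}\label{120:section}

Theorem \ref{main:teo} follows from Theorem \ref{criterion:teo} and the next result.

\begin{teo}\label{120:teo}
The adjacency graph $\Delta$ of the facets of the right-angled 120-cell has a good splitting.
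\end{teo}

\subsection{The combinatorics}
We recall the quaternionic description of $\Delta$, see \cite{CS}. Let $\varphi$ be the golden ratio and $\psi=\varphi^{-1}$. The vertices of $\Delta$ are the elements of the binary icosahedral group $I^*$. This consists of the group $T^*$ of the 24 Hurwitz units, together with the even permutations of $\frac12(\pm\varphi,\pm1,\pm\psi,0)$. Two vertices are adjacent when their scalar product is $\varphi/2$.

Left and right multiplications by $I^*$ preserve $\Delta$. The five left cosets of $T^*$ form a colouring, and left multiplication permutes them 2-transitively. Since the polytope is compact and hyperbolic, $\Delta$ has no induced 4-cycles.

Let $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$. An element of $I^*\setminus T^*$ has exactly one coordinate equal to $\pm\varphi/2$. So if $n$ and $n'$ lie in distinct cosets of $T^*$, there is a unique $e=e(n,n')\in Q_8$ with $ne\sim n'$, and the edges between $nQ_8$ and $n'Q_8$ are precisely
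\[ neq\sim n'q,\qquad q\in Q_8. \]

Let $\tau$ be the automorphism $i\mapsto j\mapsto k\mapsto i$, and set
\begin{align*}
a_1&=\tfrac12(\varphi,1,\psi,0),&a_2&=\tfrac12(\varphi,0,-1,\psi),\\
a_3&=\tfrac12(\varphi,-\psi,0,-1),&d&=\tfrac12(\varphi,1,-\psi,0).
\end{align*}
Set also $b_m=\tau(a_m)$ and $c_m=\tau(b_m)$. The neighbours of $1$ are the $a_m,b_m,c_m$ and $d,\tau d,\tau^2d$, one in each coset of $Q_8$ outside $T^*$. We have $d^{-1}\tau(d)=\frac12(1,-1,1,-1)\in T^*$, and conjugation by $i$ sends $d,\tau d,\tau^2d$ to $a_1,a_2,a_3$. Hence the five cosets of $T^*$ are
\[ \calB_1=T^*,\quad\calB_2=dT^*,\quad A=\bigcup_m a_mQ_8,\quad B=\bigcup_m b_mQ_8,\quad C=\bigcup_m c_mQ_8. \]
We take $S=A\cup B\cup C$. Its edges are listed in Table \ref{edges:table}. The first block is checked by computing nine scalar products, and the others are obtained by applying $\tau$. In the same way one finds
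\begin{equation}\label{links:eqn}
\begin{aligned}
\lk(1)\cap S&=\{a_1,\ a_2,\ a_3,\ b_1,\ b_2,\ b_3,\ c_1,\ c_2,\ c_3\},\\
\lk(d)\cap S&=\{a_1,\ a_2,\ a_3i,\ -b_1j,\ b_2,\ b_3i,\ c_1,\ c_2i,\ c_3\}.
\end{aligned}
\end{equation}

\begin{table}[ht]
\begin{center}
\begin{tabular}{c|ccc}
&$b_1$&$b_2$&$b_3$\\ \hline
$a_1$&$1$&$1$&$-i$\\
$a_2$&$j$&$-k$&$1$\\
$a_3$&$k$&$1$&$1$
\end{tabular}
\qquad
\begin{tabular}{c|ccc}
&$c_1$&$c_2$&$c_3$\\ \hline
$b_1$&$1$&$1$&$-j$\\
$b_2$&$k$&$-i$&$1$\\
$b_3$&$i$&$1$&$1$
\end{tabular}
\qquad
\begin{tabular}{c|ccc}
&$a_1$&$a_2$&$a_3$\\ \hline
$c_1$&$1$&$1$&$-k$\\
$c_2$&$i$&$-j$&$1$\\
$c_3$&$j$&$1$&$1$
\end{tabular}
\vspace{.2cm}
\nota{The entry $e$ in row $n$ and column $n'$ means that $neq\sim n'q$ for all $q\in Q_8$.}
\label{edges:table}
\end{center}
\end{table}

In the graph spanned by $A\cup B$, the entries equal to $1$ show that all the $a_m$ and $b_m$ lie in one component. This component also contains $-a_1i$ and $a_2j$, so it is invariant under right multiplication by $Q_8$, and it is the whole graph. By 2-transitivity $\calG$ is connected. It is 3-regular, so it contains a cycle, and every vertex of $S$ has neighbours in $\calB$.

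The map $\tau$ and the right multiplications by $T^*$ preserve the splitting, and they generate a group that is transitive on the edges of $\calG$. So it only remains to find a function adapted to the edge $\{1,d\}$.

\subsection{The state}
Let $A_0$ and $B_0$ consist of the vertices $a_mq$ and $b_mq$ with $q\in\{\pm1,\pm k\}$. Let $C_0$ consist of the vertices $c_mq$ with $q\in\{\pm1,\pm i\}$. We denote by $A_1,B_1,C_1$ their complements in $A,B,C$. We modify these sets at the three vertices
\[ x_1=a_3i,\qquad x_2=b_2,\qquad z=-a_2k, \]
by setting
\[ A_0'=A_0\setminus\{z\},\quad A_1'=(A_1\setminus\{x_1\})\cup\{z\},\quad B_0'=B_0\setminus\{x_2\},\quad B_1'=B_1. \]
We colour $S$ with the five classes $A\setminus\{x_1\}$, $B\setminus\{x_2\}$, $C$, $\{x_1\}$, $\{x_2\}$. We choose a state $s$ that is negative on $A_1'\cup B_1'\cup C_1$ and positive elsewhere, that is constant on each of the sets
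\[ \{a_1,a_2,a_3\},\qquad\{b_1,b_3\},\qquad\{-b_1j,b_3i\},\qquad\{c_1,c_2,c_3,c_2i\}, \]
and whose values are otherwise distinct.

\begin{lemma}\label{legal:lemma}
The state $s$ is legal.
\end{lemma}
\begin{proof}
The vertex $x_1$ is adjacent to $c_3i\in C_0$ and to $-c_1j\in C_1$. The vertex $x_2$ is adjacent to $c_3\in C_0$ and to $-c_1k\in C_1$. So it suffices to show that the eight sets $A_l'\cup B_m'\cup C_r$ span connected graphs. We will use that $z$ is adjacent to $b_1i\in B_1'$, to $-b_3k\in B_0'$, and to $c_2i$.

\medskip
\emph{The case $l=m$.} As $q$ varies in $\{\pm1,\pm k\}$, the paths
\[ a_3q\sim b_2q\sim a_1q\sim b_1q\sim a_3kq \]
form a cycle of length 16 in $A_0\cup B_0$. The remaining vertices of $A_0\cup B_0$ lie on the paths
\[ a_3q\sim b_3q\sim a_2q\sim b_2kq, \]
whose two ends are on the cycle. The graph stays connected if we remove $b_2$ and $-a_2k$, so $A_0'\cup B_0'$ is connected. It also stays connected if we remove $a_3$. Multiplying on the right by $i$, we see that $(A_1\cup B_1)\setminus\{x_1\}$ is connected. Since $z\sim b_1i$, so is $A_1'\cup B_1'$.

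For every $q\in Q_8$ we have
\[ b_1q\sim c_1q\sim b_3iq,\qquad b_1q\sim c_2q\sim-a_1iq,\qquad b_3q\sim c_3q\sim-b_1jq. \]
So every vertex of $C$ has a neighbour in $A_0'\cup B_0'$ and a neighbour in $A_1'\cup B_1'$. This settles the four sets with $l=m$.

\medskip
\emph{The case $l\neq m$.} Let $\Theta=A_0\cup B_1\cup C_0$. The path
\[ c_1\sim a_2\sim c_3\sim a_3\sim c_2\sim-b_2i\sim-c_3i\sim-b_3i\sim-c_1 \]
and its opposite form a cycle of length 16 in $\Theta$. The other 20 vertices of $\Theta$ are attached to the cycle by the following paths and their opposites:
\begin{gather*}
c_1\sim a_3k,\qquad c_3\sim-b_1j,\qquad c_3i\sim a_1k\sim-b_3j,\\
c_1\sim a_1\sim c_2i\sim b_1i\sim c_1i\sim b_2j,\qquad c_2i\sim-a_2k.
\end{gather*}
We get a spanning subgraph of $\Theta$ that is a cycle with some trees attached. No tree is attached at $\pm a_2$, $\pm a_3$, $\pm c_2$ or $\pm b_2i$, and the vertices $\pm a_2k$, $\pm a_3k$, $\pm b_2j$ are leaves. The four sets that we must consider are obtained from the right translates of $\Theta$ as follows.
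\begin{itemize}
\item From $\Theta=A_0\cup B_1\cup C_0$ we remove the leaf $z$.
\item From $\Theta k=A_0\cup B_1\cup C_1$ we remove $z=(-a_2)k$, a vertex of the cycle with no tree attached.
\item From $\Theta j=A_1\cup B_0\cup C_1$ we remove the leaves $x_1=(-a_3k)j$ and $x_2=(-b_2j)j$. Then we add $z$, which is adjacent to $-b_3k$.
\item From $\Theta i=A_1\cup B_0\cup C_0$ we remove $x_1=a_3i$ and $x_2=(-b_2i)i$. This separates from the rest only the vertex $c_2i$, which lies between them on the cycle. Then we add $z$, which joins $c_2i$ to $-b_3k$.
\end{itemize}
In each case the result is connected.
\end{proof}

\subsection{Proof of Theorem \ref{120:teo}}
Let $h$ and $\chi$ be associated with the state $s$. We use the three parts of Proposition \ref{state:prop}. By Lemma \ref{legal:lemma} the kernel of $\chi$ is finitely generated. By (\ref{links:eqn}) and the choice of $s$, the function $h$ has uniformly bounded oscillation on the cosets of $H_1$ and of $H_d$.

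Let $f\in\calB$ be different from $1$ and $d$. It has a neighbour $x\in c_1Q_8$ and a neighbour $x'\in c_3Q_8$, and $s(x)\neq s(x')$ unless $x=c_1$ and $x'=c_3$. The common neighbours of $c_1$ and $c_3$ are pairwise adjacent, because $\Delta$ has no induced 4-cycles. So at most two of them lie in $\calB$, and these are $1$ and $d$. Therefore $s(x)\neq s(x')$, and $\chi$ is non-trivial on the stabilizer of every face of type $f$.

Hence $h$ is adapted to $\{1,d\}$. This proves Theorem \ref{120:teo}, and with it Theorem \ref{main:teo}. \qed

\section{Related Results and Open Questions}\label{questions:section}

We prove the corollaries stated in the introduction, and we point out what our method leaves open. Throughout, $M$ and $N$ are as in (\ref{sequence:eqn}) and are given by Theorem \ref{main:teo}.

\subsection{The geometry of the covering}
The group $Q$ acts on $\matH^4/N$ by deck transformations, with quotient $M$. So $\matH^4/N$ is quasi-isometric to $Q$, and it has a Cantor set of ends if $Q$ is free of rank two. This proves Corollary \ref{action:cor}. In comparison, a hyperbolic 3-manifold with finitely generated fundamental group has a compact core \cite{Sc}, and finitely many ends.

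\subsection{Expanders of bounded rank}
We prove Corollary \ref{expander:cor}. Take $Q=\matZ^2\rtimes\SL_2(\matZ)$. The subgroup $Q_m=(m\matZ)^2\rtimes\SL_2(\matZ)$ has index $m^2$ and is generated by four elements. Let $M_m\to M$ be the corresponding covering. Its volume tends to infinity, its injectivity radius is at least that of $M$, and the rank of $\pi_1(M_m)$ exceeds that of $N$ by at most four.

The Schreier graphs of $Q/Q_m$ are the expanders of Margulis \cite{Ma}. By a theorem of Brooks \cite{Br}, the first eigenvalue of a family of finite coverings of a closed manifold is bounded away from zero when the Schreier graphs form a family of expanders. This concludes the proof.

\subsection{Rigidity}
We prove Corollary \ref{rigid:cor}. Its hypothesis holds, for instance, for Higman's group \cite{Hi}. Let $\mathfrak g=\mathfrak{so}(4,1)$. Since $N$ is an infinite normal subgroup of a lattice, its limit set is the whole sphere. Hence $\matH^4/N$ is its own convex core and has infinite volume, and $\mathfrak g^N=0$. The inflation-restriction sequence gives
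\[ H^1(N,\mathfrak g)^Q\cong H^1(\pi_1(M),\mathfrak g), \]
and the right hand side vanishes by the theorem of Calabi and Weil \cite{We}.

The space $H^1(N,\mathfrak g)$ has finite dimension because $N$ is finitely generated. Finitely generated linear groups are residually finite, so $Q$ acts trivially on it. Therefore $H^1(N,\mathfrak g)=0$.

\subsection{Other lattices?}
All our manifolds are commensurable with the 120-cell. Compact right-angled polytopes do not exist in dimension $n\geq5$, see \cite{PV}, and we do not know the answer to the following.

\begin{quest}
Does Theorem \ref{main:teo} hold in every dimension $n\geq5$? Does it hold in every commensurability class of hyperbolic 4-manifolds?
\end{quest}

Our argument only controls the generators of $N$, and says nothing about its relations.

\begin{quest}
Is there a closed real hyperbolic manifold whose fundamental group surjects onto a non-abelian free group with finitely presented kernel?
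\end{quest}

\begin{thebibliography}{99}

\bibitem{Ba} L. Battista. Infinitesimal rigidity for cubulated manifolds. arXiv:2112.10696, 2021.

\bibitem{BM} L. Battista and B. Martelli. Hyperbolic 4-manifolds with perfect circle-valued Morse functions. {\em Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem{BB} M. Bestvina and N. Brady. Morse theory and finiteness properties of groups. {\em Invent. Math.}, 129:445--470, 1997.

\bibitem{BS} I. Biringer and J. Souto. A finiteness theorem for hyperbolic 3-manifolds. {\em J. London Math. Soc.}, 84:227--242, 2011.

\bibitem{BH} M. R. Bridson and A. Haefliger. {\em Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{Br} R. Brooks. The spectral geometry of a tower of coverings. {\em J. Differential Geom.}, 23:97--107, 1986.

\bibitem{CL} M. Casals-Ruiz and J. Lopez de Gamiz Zearra. On finitely generated normal subgroups of right-angled Artin groups and graph products of groups. Preprint.

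\bibitem{CS} J. H. Conway and D. A. Smith. {\em On quaternions and octonions}. A K Peters, 2003.

\bibitem{D} M. W. Davis. {\em The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem{G} L. Greenberg. Discrete groups of motions. {\em Canad. J. Math.}, 12:415--426, 1960.

\bibitem{Guo} L. Guo. Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle. arXiv:2611.30871, 2026.

\bibitem{HW} F. Haglund and D. T. Wise. Special cube complexes. {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{He} J. Hempel. {\em 3-Manifolds}. Annals of Mathematics Studies 86, Princeton University Press, 1976.

\bibitem{Hi} G. Higman. A finitely generated infinite simple group. {\em J. London Math. Soc.}, 26:61--64, 1951.

\bibitem{IMM5} G. Italiano, B. Martelli, and M. Migliorini. Hyperbolic 5-manifolds that fiber over $S^1$. {\em Invent. Math.}, 231:1--38, 2023.

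\bibitem{IMM8} G. Italiano, B. Martelli, and M. Migliorini. Hyperbolic manifolds that fibre algebraically up to dimension 8. {\em J. Inst. Math. Jussieu}, 23, 2024.

\bibitem{JNW} K. Jankiewicz, S. Norin, and D. T. Wise. Virtually fibering right-angled Coxeter groups. {\em J. Inst. Math. Jussieu}, 20:957--987, 2021.

\bibitem{Ka1} M. Kapovich. On normal subgroups in the fundamental groups of complex surfaces. arXiv:math/9808085, 1998.

\bibitem{Ka2} M. Kapovich. Kleinian groups in higher dimensions. {\em Progress in Mathematics}, 265:485--562, 2007.

\bibitem{Ki} D. Kielak. Residually finite rationally solvable groups and virtual fibring. {\em J. Amer. Math. Soc.}, 33:451--486, 2020.

\bibitem{Ma} G. A. Margulis. Explicit constructions of expanders. {\em Problemy Pereda\v{c}i Informacii}, 9(4):71--80, 1973.

\bibitem{PV} L. Potyagailo and E. Vinberg. On right-angled reflection groups in hyperbolic spaces. {\em Comment. Math. Helv.}, 80:63--73, 2005.

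\bibitem{R} E. Rips. Subgroups of small cancellation groups. {\em Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem{Sc} G. P. Scott. Compact submanifolds of 3-manifolds. {\em J. London Math. Soc.}, 7:246--250, 1973.

\bibitem{We} A. Weil. On discrete subgroups of Lie groups (II). {\em Ann. of Math.}, 75:578--602, 1962.

\end{thebibliography}

\end{document}
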